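\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{teoalpha}{Theorem}
\newtheorem{coralpha}{Corollary}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[pro]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Frac}{Frac}

\title{Zero loci of $p$-adic normal functions are algebraic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue over $p$-adic fields of the Green--Griffiths conjecture: for a family of homologically trivial cycles over a number field, and at almost every finite place, the zero locus of the local \'etale Abel--Jacobi invariant is algebraic. There is no restriction on the dimension of the base, or on the ramification or reduction of the points. We also show that a normal function with a Zariski dense set of integral $\ZZ_p$-adic zeros is, up to a multiple and a constant, a section of an abelian scheme.
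\end{abstract}

\maketitle

\section{Introduction}

Let $f:X\to B$ be a smooth projective morphism of smooth varieties over a number field $F$, and let $Z\in\operatorname{CH}^{n+1}(X)$ be homologically trivial on the geometric fibers. Every place of $F$ attaches a normal function to $Z$. An embedding $F\subseteq\CC$ gives Griffiths' holomorphic section $\nu_Z$ of the family of intermediate Jacobians. A finite place $v$ gives, for each finite extension $L/F_v$ and each $b\in B(L)$, the \'etale Abel--Jacobi invariant
$$
\nu_{Z,v}(b)\in H^1\bigl(L,\,H^{2n+1}(X_{\bar b},\widehat\ZZ(n+1))/\mathrm{torsion}\bigr).
$$
We call $b\in B(\bar F_v)$ a \emph{zero} of $\nu_{Z,v}$ if this class vanishes for some $L$ over which $b$ is defined.

Green and Griffiths conjectured that the zero locus of $\nu_Z$ is algebraic, and this was proved by Brosnan--Pearlstein \cite{BP} and Schnell \cite{Sch}. Charles \cite{Cha} compared the complex and \'etale invariants over finitely generated fields and asked for an \'etale counterpart of such results. For algebraically trivial cycles, Achter, Casalaina-Martin and Vial \cite{ACMV} showed that $\nu_Z$ is a section of an abelian scheme, with everything defined over $F$. Kummer theory then describes the zeros at the finite places as well.

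For other cycles there is no such abelian scheme, and the available results restrict the points under consideration. Cadoret--Tamagawa \cite{CT} treat points of bounded degree on a curve over a number field. The method of Lawrence--Venkatesh \cite{LV} treats integral points over one fixed $p$-adic field, which lie in finitely many closed polydiscs. We prove algebraicity for all points at once.

\begin{teoalpha}\label{T:main}
For all but finitely many places $v$ of $F$, the zeros of $\nu_{Z,v}$ are the $\bar F_v$-points of a closed subvariety of $B_{F_v}$.
\end{teoalpha}

The theorem rests on a converse to the algebraicity statement of \cite{ACMV}. Fix an isomorphism $\bar F_v\cong\CC$, and let $Y\subseteq B_{\bar F_v}$ be an irreducible subvariety. Say that $\nu_Z$ is \emph{of abelian type and of dimension at most $g$} on $Y$ if the following holds on some smooth variety that is dominant and generically finite over $Y$: a nonzero multiple of $\nu_Z$ is the sum of a constant section and an algebraic section of an abelian scheme of relative dimension at most $g$ contained in the intermediate Jacobian.

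\begin{teoalpha}\label{T:abelian}
Fix a model $\mathcal B$ of $B$ of finite type over $\OO_F$. The following holds for all but finitely many places $v$, where $p$ denotes the residue characteristic. Suppose that one of these sets meets $Y$ in a Zariski dense subset:
\begin{enumerate}
\item[(a)] the zeros of $\nu_{Z,v}$;
\item[(b)] the points of $\mathcal B(\OO_{\bar F_v})$ that are zeros of the $\ZZ_p$-component of $\nu_{Z,v}$.
\end{enumerate}
Then $\nu_Z$ is of abelian type and of dimension at most $\dim Y$ on $Y$.
\end{teoalpha}

The excluded places do not depend on $Y$. For a section of an abelian scheme, the set (b) consists of the integral points where the section is torsion of order prime to $p$. In that case Theorem~\ref{T:abelian} is part of the relative Manin--Mumford theorem of Gao--Habegger \cite{GH}, obtained here without heights or point counting. Earlier $p$-adic work on abelian varieties includes \cite{Ray,Col,Bui} and, for points of bounded ramification, \cite{DS}.

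Here are two consequences.

\begin{coralpha}\label{C:compare}
Suppose that $B$ is geometrically connected and that $R^{2n+1}f_*\QQ$ has no nonzero section over $B_\CC$. For almost all $v$, and for any isomorphism $\bar F_v\cong\CC$, the functions $\nu_{Z,v}$ and $\nu_Z$ have the same zeros on a dense Zariski open subset of $B_\CC$.
\end{coralpha}

\begin{coralpha}\label{C:Ceresa}
Let $g\ge3$. For almost all $p$, the pointed curves of genus $g$ over $\bar\QQ_p$ with good reduction whose Ceresa cycle has trivial local $\ZZ_p$-adic Abel--Jacobi invariant are not Zariski dense in $\mathcal M_{g,1}$.
\end{coralpha}

We explain where the difficulty lies. At a zero $b$, the extension of Galois representations defined by $Z_b$ splits. The splitting gives a horizontal, Frobenius-invariant section $\sigma$ of a vector bundle on the residue polydisc of $b$, and $\sigma(b)$ lies in the step $\Fil^0$ of the Hodge filtration. On a closed polydisc this is an analytic condition with finitely many components. But there are infinitely many residue polydiscs, each with its own $\sigma$. Moreover, $\sigma$ is usually unbounded, and ramified points approach the boundary of the polydisc. So there is no single analytic space to which one could apply Chow's theorem. The points need not be algebraic over $F$, so heights are not available either.

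The proof starts from a Zariski dense set of zeros. In \S\ref{S:crys} we attach to each a section $\sigma$ satisfying an integrality condition, and in \S\ref{S:spread} we show that almost all of these sections are specializations of a single one. The main step is \S\ref{S:bounded}: the integrality condition confines the zeros, however ramified, to a region on which $\sigma$ is a bounded power series in finitely many auxiliary variables. In \S\ref{S:deform} this lets us deform one zero so that the corresponding sections form an orbit of a linear Frobenius map. The analytic closure of that orbit is algebraic. An Ax--Schanuel argument in \S\ref{S:end} then produces the abelian scheme.

Several ideas are borrowed. The polynomial nature of Frobenius-stable germs is used by Esnault--Kerz \cite{EK}, and perfectoid points enter Manin--Mumford problems in the work of Xie \cite{Xie}. The two devices of \S\ref{S:bounded} are modeled on the summation formula for multiplier ideals \cite{Mus} and on the description of test ideals in \cite{BMS}. The argument of \S\ref{S:AS} follows Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}.

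We do not show that the subvariety of Theorem~\ref{T:main} descends to $F$, and we do not treat the excluded places. The conjecture of Charles that the complex zero locus is defined over $F$ is not settled here.

\subsection*{Notation and conventions}
We write $\HH=R^{2n+1}f_*\ZZ(n+1)/\mathrm{torsion}$. The cycle defines an extension
$$
0\longrightarrow\HH\longrightarrow\EE\longrightarrow\ZZ\longrightarrow0
$$
of admissible variations of mixed Hodge structure. It also defines compatible extensions $\EE_\ell$ of lisse $\ZZ_\ell$-sheaves on $B$, whose fibers represent the \'etale Abel--Jacobi invariants \cite[\S9]{Jan}, \cite[\S2]{Cha}. Betti fibers are denoted $H\subset E$, and the filtered algebraic connection is $(\mathcal E,\nabla,\Fil^\bullet)$. A vector \emph{lies over $m$} if its image in the rank one quotient is $m$. The \emph{topological class} $[\nu]$ is the class of the extension of Betti local systems.

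We write $W(\cdot)$ for Witt vectors and $\phi$ for their Frobenius. If $x=\sum_kp^k[a_k]$, we call the $a_k$ the \emph{digits} of $x$. The terms with $k\ge0$ form the integral part $\lfloor x\rfloor$, and $\{x\}=x-\lfloor x\rfloor$ is the polar part. The valuation $\val$ on $\CC_p$ and on its tilt $\CC_p^\flat$ is normalized by $\val(p)=1$. On $A_{\rm inf}[1/p]$ we use the multiplicative valuation
$$
\val_1\Bigl(\sum p^k[a_k]\Bigr)=\inf_k\,\bigl(k+\val(a_k)\bigr).
$$
The corresponding completion contains $B^+_{\rm cris}$, and $\val_1\ge0$ on $A_{\rm cris}$.

\section{The crystalline description of the zeros}\label{S:crys}

\subsection{Good strata}\label{S:good}
Fix a compactification $\bar B$ of $B$. Over a dense open subset of any subvariety of $B$, the extension $\EE$ is a subquotient of the relative cohomology of the complement of the support of a cycle representing $Z$ \cite[Lem.~9.4]{Jan}. This remains true after replacing that complement by a smooth proper modification. Apply semistable reduction \cite{ALT} and Noetherian induction. We find that $B$ is covered by the images of finitely many smooth varieties $S$, each geometrically connected over a number field and finite \'etale over its image, with the following properties. There is a simple normal crossings compactification $\bar S$ mapping to $\bar B$. The pull-back of $\EE$ is a subquotient of the relative cohomology of a projective semistable family over $\bar S$ with a horizontal divisor removed. In particular its local monodromy is unipotent.

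Fix one such $S$, of dimension $d>0$, and let $r$ be the rank of $\EE$. Let $M$ be Deligne's extension of $\mathcal E$ to $\bar S$, and let $M^H\subset M$ correspond to $\HH$. Spread these data out. Let $K$ be the completion of the ground field at a place above $p$, with residue field $k$. After discarding finitely many $p$, we may assume that $K/\QQ_p$ is unramified, that
\begin{equation}\label{E:large}
p>16rd+1,
\end{equation}
and that the following three statements hold.

\smallskip\noindent
(G1) The pair $(\bar S,S)$ has a smooth proper model $(\bar{\mathcal S},\mathcal S)$ over $\OO_K$ with relative normal crossings boundary. On it, $M$ is a vector bundle with a logarithmic connection having nilpotent residues. For $\ell\ne p$ the sheaf $\EE_\ell$ is lisse on $\mathcal S$. By Abhyankar's lemma it is tame along the boundary, with the same local monodromy as over $\CC$.

\smallskip\noindent
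(G2) At any $\OO_{\bar K}$-point of a boundary stratum, there is an isomorphism of the fiber of $M$ with $E\otimes\OO_{\bar K}$, compatible with the rank one quotients, which takes the residues to the logarithms of monodromy up to a common unit. Indeed, the scheme of such isomorphisms is smooth and surjective over the stratum in characteristic zero, hence away from finitely many primes. We denote both tuples by $N_1,\dots,N_s$, and put $N(a)=\sum a_jN_j$.

\smallskip
For the third statement, a \emph{chart} is an affine open subset $\mathcal U$ of a smooth toroidal modification of an open subset of $\bar{\mathcal S}$, on which $M$ is free, with \'etale coordinates $x_1,\dots,x_d$ such that the boundary is $x_1\cdots x_s=0$. Let $b\in S(L)\cap\mathcal U(\OO_L)$ reduce to a point $w$ of $x_1=\dots=x_s=0$. The residue polydisc of $w$ has coordinates $t_j=x_j-[x_j(w)]$ and the Frobenius lift $t_j\mapsto t_j^p$. Choosing compatible $p$-power roots of the $t_j(b)$ gives a point $t^\flat$ over $\CC_p^\flat$, and a map $t\mapsto[t^\flat]$ to $A_{\rm inf}$.

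\smallskip\noindent
(G3) The bundle $M[1/p]$ is a logarithmic $F$-isocrystal, with Frobenius $\Phi$. For every chart there is a constant $c$ such that, for all $L$ and $b$ as above, there is an isomorphism
$$
\EE_{p,b}\otimes B_{\rm cris}\cong M\otimes_{t\mapsto[t^\flat]}B_{\rm cris}
$$
taking $\EE_{p,b}$ into $(p\mathbf t)^{-c}M\otimes A_{\rm cris}$, where $\mathbf t$ is Fontaine's period of $\ZZ_p(1)$. It respects Frobenius, the filtrations and the Galois actions, the action on the right being defined through the connection. This is the restriction to $b$ of Faltings' comparison theorem for proper log smooth morphisms, which applies once $p$ is large compared with the relative dimension \cite[Thms.~2.6$'$ and 6.2]{Fal}.

\smallskip
Let $M_0$ be the fiber of $M$ at $t=0$, and put $a_j=\operatorname{ord}_Lx_j(b)$ for $j\le s$.

\begin{lem}\label{L:Tate}
In this situation, after enlarging $c$ independently of $L$ and $b$, the following hold.
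\begin{enumerate}
\item The eigenvalues of a linear power of $\Phi$ on $M_0^H[1/p]\cap\ker N(a)$ have weight at most $-1$. Moreover, $H^0(L,\HH_{\ell,b})=0$ for all primes $\ell$.
\item Let $e\in\EE_{p,b}$ be Galois invariant and lie over $1$. Then there is $\sigma^0\in p^{-c}M_0$, defined over a finite unramified extension and lying over $1$, with $\Phi\sigma^0=\sigma^0$ and $N(a)\sigma^0=0$.
\item If in addition $N_j\sigma^0=0$ for all $j$, then $\sigma=\lim_k\Phi^k\sigma^0$ is a horizontal section on the residue polydisc, and
$$
\sigma(b)\in\Fil^0,\qquad \val_1\sigma([t^\flat])\ge-c .
$$
\end{enumerate}
\end{lem}

\begin{proof}
By Dwork's trick there is a Frobenius-equivariant trivialization $U(t)$ of $M$ on the open polydisc, with $U(0)=1$, in which the connection has constant residues $N_j$. Evaluating the multivalued horizontal sections at $[t^\flat]$ gives the Galois invariant vectors
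\begin{equation}\label{E:Dst}
U([t^\flat])\exp\Bigl(-\sum N_j\log[t_j^\flat]\Bigr)m,\qquad m\in M_0[1/p].
\end{equation}
This identifies $D_{\rm st}(\EE_{p,b})$ with $M_0[1/p]$, after an unramified extension of scalars, and the monodromy operator with a nonzero multiple of $N(a)$.

(1) Choose a curve in the special fiber passing through $w$ with contact orders $a_j$. On it, $M^H$ and the $\HH_\ell$ for $\ell\ne p$ are pure of weight $-1$. The weights on $\ker N(a)$ are therefore at most $-1$, by \cite[Thm.~10.8]{Cre} and \cite[Lem.~1.8.1]{Del} respectively. For $\ell=p$ this proves the assertion on invariants. For $\ell\neq p$, the Galois groups of $L$ and of the local field of the curve both act through the tame local fundamental group at $w$. By (G1) the inertia invariants are $\ker N(a)$ in both cases, and the Frobenius weights agree.

(2) Write $e$ in the form \eqref{E:Dst}, with $m=\sigma^0$. Since $e$ is crystalline and fixed by Frobenius, we have $N(a)\sigma^0=0$ and $\Phi\sigma^0=\sigma^0$. Hence each $t_j^\flat$ in the exponential can be divided by a power of $p^\flat$ so as to become a unit. It follows that $e\in M\otimes B^+_{\rm cris}$, and that $e$ specializes to $\sigma^0$ under $B^+_{\rm cris}\to W(\bar k)[1/p]$. As $\val_1$ is multiplicative, (G3) bounds $\val_1(e)$ from below. This also bounds $\sigma^0$.

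(3) Now $\sigma=U(t)\sigma^0$ and $e=\sigma([t^\flat])$. Apply Fontaine's map $\theta$ to $e\in\Fil^0$.
\end{proof}

\subsection{Zeros near the boundary}
To apply part (3) we need $\sigma^0$ to be killed by every residue. This can be arranged after one toroidal modification.

\begin{lem}\label{L:fan}
Fix a connected boundary stratum of $\bar S_\CC$ and an integer $m>0$. There is a regular fan subdividing $\mathbb R_{\ge0}^s$ with the following property. If $a\in\ZZ^s_{>0}$ and $N(a)$ kills an element of the lattice $E$ lying over $m$, then some element of $E_\CC$ lying over $1$ is killed by $N(a')$ for every $a'$ in the smallest cone containing $a$.
\end{lem}

\begin{proof}
Form graded pieces for the relative weight filtration, which does not depend on $a$. Since $H$ has weight $-1$, the map $N(a)$ is injective on $\gr_kH$ for $k\ge0$, and $\gr_0H\to\gr_{-2}H$ is bijective. So there is a unique $e(a)\in\gr_0E_\QQ$ lying over $1$ and killed by $N(a)$. It has type $(0,0)$. Under the hypothesis of the lemma, $me(a)$ is integral.

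The split limit mixed Hodge structure $\gr E$, with the operators $N_j$, generates an admissible nilpotent orbit. For $y$ large, $e(a)$ is the unique real vector over $1$ in $\exp(iyN(a))\Fil^0$. The real splitting of an admissible variation is bounded on vertical strips \cite[\S2]{BP}. Hence the $e(a)$ are bounded, and only finitely many of them, say $e_1,\dots,e_h$, satisfy the hypothesis. Choose the fan so that each set $\{a'\ge0:N(a')e_k=0\}$ is a union of cones. Finally, lift $e_k$ to $E_\CC$ by Deligne's bigrading, which is compatible with all the $N_j$.
\end{proof}

From now until the end of \S\ref{S:deform}, let $Y\subseteq S_{\bar K}$ be irreducible, and let $(b_i)_{i\in I}$ be a Zariski dense family of points of $Y$, all lying over the set (a) or all lying over the set (b) of Theorem~\ref{T:abelian}. Choose an ultrafilter on $I$ containing $\{i:b_i\notin Y'\}$ for every proper closed subset $Y'\subset Y$. The words \emph{almost all $i$} refer to this ultrafilter, and we freely discard the other indices.

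\begin{pro}\label{P:chart}
There is a chart $\mathcal U$ in which almost every $b_i$ is integral, reduces to a point $w_i$ of $x_1=\dots=x_s=0$, and satisfies the hypothesis of Lemma~\ref{L:Tate}(3).
\end{pro}

\begin{proof}
Almost all $b_i$ reduce to the same connected stratum in the same chart of $\bar{\mathcal S}$. In case (b), for large $p$, the boundary components through $w_i$ map generically into $B$. Thus all $N_j$ vanish, and we are done.

In case (a), let $a$ be the vector of contact orders of $b_i$. Consider the linear equation $N(a)e=0$, with $e\in E$ lying over $p^c$. It is solvable over $\ZZ_\ell$ for $\ell\ne p$ by (G1), because $\EE_{\ell,b_i}$ splits. It is solvable over $\ZZ_p$ by (G2) and Lemma~\ref{L:Tate}(2). So it is solvable over $\ZZ$. Make the modification given by Lemma~\ref{L:fan} with $m=p^c$, and choose a new chart containing almost all $b_i$.

In the new chart, the vectors of $M_0[1/p]$ that lie over $1$ and are killed by all residues form a nonempty affine space, stable under $\Phi$. By Lemma~\ref{L:Tate}(1), a linear power of $\Phi$ has a fixed point in this space, and that is its only fixed point over $1$ in $\ker N(a)$. Hence it equals $\sigma^0$.
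\end{proof}

Write $\sigma_i^0$, $\sigma_i$ and $t_i^\flat$ for the data attached to $b_i$.

\section{Spreading the Frobenius splittings}\label{S:spread}

The functions on $\mathcal U_k$ that vanish at almost all $w_i$ form a prime ideal. Let $T$ be a smooth affine dense open subset of the corresponding variety, on which the Newton polygon of $M/(x_1,\dots,x_s)$ is constant. Let $\Lambda$ be the perfection of the coordinate ring of the universal profinite \'etale cover of $T$. It is a domain, integral over $\OO(T)$. Consequently, for any choice of lifts $\tilde w_i:\Lambda\to\bar k$ of the $w_i$, a nonzero element of $\Lambda$ is nonzero at almost all $\tilde w_i$.

Pull $M$ back along the map
$$
\OO(\mathcal U)\longrightarrow W(\Lambda)[[t]],\qquad x_j\longmapsto[x_j|_T]+t_j .
$$
For the lift $t_j\mapsto t_j^p$, Frobenius is $\Phi=A(t)\phi$, where $p^cA$ has entries in $W(\Lambda)[[t]]$ after enlarging $c$. Specializing at $\tilde w_i$ recovers the residue polydisc of $w_i$.

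\begin{pro}\label{P:spread}
There is $\sigma^0\in W(\Lambda)[1/p]^r$, lying over $1$, fixed by $A(0)\phi$ and killed by the $N_j$, and there are lifts $\tilde w_i$, such that $\sigma^0(\tilde w_i)=\sigma_i^0$ for almost all $i$.
\end{pro}

\begin{proof}
Let $\mathbb A$ be the set of vectors with the three listed properties. The slope filtration exists over $T$ and splits over its perfection, and the isoclinic pieces become constant over $\Lambda$; see \cite[\S2]{Kat} and \cite[\S\S3--4]{Ked}. Hence $\mathbb A$ is a finite-dimensional affine space over $\QQ_p$, and specialization identifies it with the analogous set at any geometric point. The group $\pi_1(T)$ acts on $\mathbb A$ through a compact $p$-adic Lie group $\Gamma$.

Choose any lifts $\tilde w_i$, and view the $\sigma_i^0$ as points of $\mathbb A$. Almost all of them lie in a compact set. Indeed, the integral $\Phi$-invariant vectors form a lattice, and its finitely many nonzero classes modulo $p$ remain nonzero at almost all $\tilde w_i$. So the bound of Lemma~\ref{L:Tate}(2) is a bound in this lattice.

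Let $\mathbf G$ be the identity component of the Zariski closure of $\Gamma$. A power $\gamma_i\in\mathbf G$ of the Frobenius element at $\tilde w_i$ fixes $\sigma_i^0$. By Lemma~\ref{L:Tate}(1), its linear part does not have $1$ as an eigenvalue. So $\sigma_i^0$ is the unique fixed point of the semisimple part of $\gamma_i$, and hence of any maximal torus containing it. Maximal tori are conjugate, so the $\sigma_i^0$ lie in one orbit $O$ of $\mathbf G$.

A Levi subgroup has a fixed point in $\mathbb A$, which must lie in $O$. Thus $O$ is an orbit of the unipotent radical, and is closed. The stabilizers contain Cartan subgroups, so the derived group of $\mathbf G$ is transitive on $O$. Its Lie algebra is contained in $\operatorname{Lie}\Gamma$ \cite[Cor.~7.9]{Bor}. The $\Gamma$-orbits in $O(\QQ_p)$ are therefore open.

Let $\sigma^0\in O(\QQ_p)$ be the limit of the $\sigma_i^0$ along the ultrafilter. Almost every $\sigma_i^0$ lies in $\Gamma\sigma^0$, and we change $\tilde w_i$ accordingly.
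\end{proof}

Put $\sigma=\lim_k\Phi^k\sigma^0$. This is a horizontal power series, convergent on the open polydisc, which specializes to $\sigma_i$ at $\tilde w_i$. Multiplying the basis of $M$ by a power of $p$, we arrange that
\begin{equation}\label{E:integral}
\sigma^0\in W(\Lambda)^r,\qquad\val_1\sigma_i([t_i^\flat])\ge0 .
\end{equation}
This does not change the matrices of $\nabla$ and $\Phi$.

\section{Bounded equations near the ramified zeros}\label{S:bounded}

Fix $\varpi=p^{1/5}$. This section proves the following statement.

\begin{pro}\label{P:bounded}
After shrinking $T$, there are $g_1,\dots,g_l\in W(\Lambda)[[t]]$ and a vector $P$ with entries in $W(\Lambda)[\varpi][[t,y_1,\dots,y_l]][1/p]$ such that:
\begin{enumerate}
\item $|g_j(\tilde w_i,t(b_i))|<|\varpi|$ for all $j$ and almost all $i$;
\item $\sigma(t)=P(t,g(t)/\varpi)$ for every specialization of $W(\Lambda)$ to the integers of a complete extension of $\CC_p$, at every point of the open polydisc where all $|g_j(t)|<|\varpi|$.
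\end{enumerate}
\end{pro}

Let $R=\Lambda[[t^{1/p^\infty}]]$ be the completed perfection of $\Lambda[[t]]$. Writing $t_j$ for $[t_j]$, we view $W(R)$ as a ring of series $\sum c_\alpha t^\alpha$ with $c_\alpha\in W(\Lambda)$ and $\alpha\in\ZZ[1/p]_{\ge0}^d$.

For an ideal $\mathfrak a\subseteq R$ and a real number $\lambda>0$, let $\mathfrak a^{(\lambda)}$ be the ideal generated by the products $\prod f_k^{e_k}$ with $f_k\in\mathfrak a$, $e_k\in\ZZ[1/p]_{\ge0}$ and $\sum e_k\ge\lambda$. The $f_k$ may be taken in any generating set. The digits of a sum of Witt vectors are homogeneous of degree one in $p$-power roots of the digits of the summands. Therefore the Witt vectors with all digits in $\mathfrak a^{(\lambda)}$ form an ideal $W(\mathfrak a^{(\lambda)})$. For example, $W((t)^{(\lambda)})$ consists of the series whose monomials all have degree at least $\lambda$. We have
\begin{equation}\label{E:split}
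W\bigl((\mathfrak a+\mathfrak b)^{(\lambda+\mu)}\bigr)\subseteq W(\mathfrak a^{(\lambda)})+W(\mathfrak b^{(\mu)}).
\end{equation}
To see this, sort the products occurring in the first digit so as to write it as $a+b$, with $a\in\mathfrak a^{(\lambda)}$, $b\in\mathfrak b^{(\mu)}$, and both in $(\mathfrak a+\mathfrak b)^{(\lambda+\mu)}$. Subtract $[a]+[b]$, divide by $p$, and repeat.

An \emph{order function} is a map $u:R\to[0,\infty]$ such that
$$
u(a+b)\ge\min(u(a),u(b)),\qquad u(ab)\ge u(a)+u(b),\qquad u(a^p)=pu(a),
$$
and $m(u):=\min_ju(t_j)>0$. Extend $u$ to vectors over $W(R)[1/p]$ as the infimum over all digits. By the same homogeneity the two inequalities persist. In particular $u(\Phi x)\ge pu(x)$.

\subsection{An approximate fixed point of Frobenius}
Put $\rho(\tau)=\Phi\tau-\tau$. Let $\mathcal T$ be the union over $\epsilon>0$ of the sets $\sigma^0+W((t)^{(\epsilon)})^r$, and define
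$$
\varphi(u)=\sup_{\tau\in\mathcal T}u(\rho(\tau)).
$$
This measures how well the equation $\Phi\tau=\tau$ can be solved without denominators. We show that one $\tau$ does well for all $u$ simultaneously.

\begin{lem}\label{L:approx}
There is $\tau\in\sigma^0+W((t)^{(1/8)})^r$ with $u(\rho(\tau))\ge\varphi(u)/2$ for every order function $u$.
\end{lem}

\begin{proof}
\emph{Step 1: Improving an approximation.}
For $\tau\in\mathcal T$, put $\tau^+=\tau+\lfloor\rho(\tau)\rfloor\in\mathcal T$ and $\delta=u(\rho(\tau))$. We claim that
\begin{equation}\label{E:improve}
u(\tau^+-\tau)\ge\delta,\qquad u(\rho(\tau^+))\ge\min(\varphi(u),p\delta).
\end{equation}
The first inequality is clear. For the second, take any $\tau'\in\mathcal T$, and put $\delta'=u(\rho(\tau'))$ and $h=\tau-\tau'$. From $h=\Phi h-\rho(\tau)+\rho(\tau')$ and $u(h)>0$ we get $u(h)\ge\min(\delta,\delta')$. Since $h$ is integral, $\{\rho(\tau)\}=\{\rho(\tau')+\Phi h\}$, and this has order at least $\min(\delta',p\delta)$. Now use
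$$
\rho(\tau^+)=\{\rho(\tau)\}+\Phi\lfloor\rho(\tau)\rfloor
$$
and take the supremum over $\tau'$.

\emph{Step 2: Making the iteration converge.}
Put $\lambda_j=\frac12+2^{-j-1}$ and $\epsilon_j=2^{-j-3}$, so that $\lambda_{j+1}=\lambda_j-2\epsilon_j$. We construct $\tau_j\in\mathcal T$, starting with $\tau_0=\sigma^0$, such that
\begin{equation}\label{E:induct}
u(\rho(\tau_j))\ge\min\bigl(\lambda_j\varphi(u),4^jm(u)\bigr)\quad\text{for all }u,
\qquad \tau_{j+1}-\tau_j\in W\bigl((t)^{(2^{j-3})}\bigr)^r .
\end{equation}

Given $\tau_j$, let $\mathfrak a$ be generated by the digits of $\rho(\tau_j^+)$, and let $\mathfrak b=(t_1^{4^j},\dots,t_d^{4^j})$. Consider the order function
$$
u_0(a)=\sup\{\lambda:a\in(\mathfrak a+\mathfrak b)^{(\lambda)}\},
$$
where the empty supremum is $0$. It satisfies $\varphi(u_0)\ge1$ and $4^jm(u_0)\ge1$. By \eqref{E:improve} and \eqref{E:induct}, $u_0(\tau_j^+-\tau_j)\ge\lambda_j>\lambda_{j+1}+\epsilon_j$. So \eqref{E:split} gives
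$$
\tau_j^+-\tau_j=h+h',\qquad h\in W(\mathfrak a^{(\lambda_{j+1})})^r,\quad h'\in W(\mathfrak b^{(\epsilon_j)})^r .
$$
Put $\tau_{j+1}=\tau_j+h'=\tau_j^+-h$. For any $u$ we have $u(h)\ge\lambda_{j+1}u(\rho(\tau_j^+))$, and hence
$$
u(\rho(\tau_{j+1}))\ge\lambda_{j+1}u(\rho(\tau_j^+))\ge\lambda_{j+1}\min\bigl(\varphi(u),p\,4^jm(u)\bigr).
$$
As $p>8$, this gives \eqref{E:induct}. The $\tau_j$ converge $t$-adically, and their limit has the required property.
\end{proof}

\subsection{Removing the $p$-power roots}
Fix $\tau$ as in Lemma~\ref{L:approx}. Each digit $a$ of $\rho(\tau)$ has a unique expansion $a=\sum_\alpha t^\alpha a_\alpha$, where $\alpha$ runs over $(\ZZ[1/p]\cap[0,1))^d$, the $a_\alpha$ lie in $\Lambda[[t]]$, and $a_\alpha\to0$. Let $J\subseteq\Lambda[[t]]$ be the ideal generated by all the $a_\alpha$, for all digits $a$.

\begin{lem}\label{L:small}
For almost all $i$, every $g\in J$ satisfies $\val g(\tilde w_i,t_i^\flat)\ge1/4$.
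\end{lem}

\begin{proof}
Specialize $\Lambda$ at $\tilde w_i$. Let $\mathbb B$ be the ball of points $\xi\in(\CC_p^\flat)^d$ with $\val(\xi-t_i^\flat)\ge1/(4d)$.

\emph{Step 1: We have $\val_1\sigma_i([\xi])\ge0$ on $\mathbb B$.}
This holds at the center by \eqref{E:integral}. We change one coordinate at a time, from $\xi_j$ to $\xi_j'$. Horizontality reads $t_j\partial_j\sigma_i=C\sigma_i$, where $C=\sum C_kt_j^k$ is integral and $C_0$ is nilpotent.

Suppose first that $\val\xi_j\ge1/(8d)$, so that the same holds for $\xi_j'$. Define $U=1+\sum_{k\ge1}U_kt_j^k$ by
$$
(k-\operatorname{ad}C_0)U_k=\sum_{h\ge1}C_hU_{k-h}.
$$
Then $(k!)^{2r}U_k$ is integral, and $\sigma_i=U\cdot\sigma_i|_{t_j=0}$. By \eqref{E:large}, $\val_1(U-1)>0$ at both points. The bound therefore passes from one to the other.

Suppose next that $\val\xi_j<1/(8d)$. Then $z=[\xi_j'/\xi_j]-1$ has $\val_1(z)\ge1/(8d)>1/(p-1)$. The value at the new point is the Taylor series $\sum_kz^k\binom{t_j\partial_j}{k}\sigma_i$, evaluated at the old one. Since $k!\binom{t_j\partial_j}{k}\sigma_i$ is an integral matrix times $\sigma_i$, the bound is again preserved.

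\emph{Step 2: Every digit $a$ of $\rho(\tau)$ has $\val a(\xi)\ge1/2$ on $\mathbb B$.}
Let $u$ be the order function $a\mapsto\val a(\tilde w_i,\xi)$. For large $k$, the vector $\tau'=\Phi^k\sigma^0$ satisfies $u(\rho(\tau'))\ge p^km(u)\ge1$. By Step 1 it also satisfies $\val_1\tau'([\xi])\ge0$, which forces $u(\{\tau'\})\ge1$. Thus $\lfloor\tau'\rfloor\in\mathcal T$ has $u(\rho(\lfloor\tau'\rfloor))\ge1$. So $\varphi(u)\ge1$, and Lemma~\ref{L:approx} applies.

\emph{Step 3: Passing to the $a_\alpha$.}
All but finitely many $a_\alpha$ have valuation at least $1$ on $\mathbb B$, and we discard those. Put $t=t_i^\flat+h$. The monomials $t^\alpha$ and $h^\beta$ with exponents in $[0,1)^d$ are integral linear combinations of one another. Write $a=\sum h^\beta a'_\beta(h)$, where the $a'_\beta$ have integer exponents. The supremum norm on $\mathbb B$ is the Gauss norm, so Step 2 gives
$$
\val a'_\beta(0)+\frac{|\beta|}{4d}\ge\frac12 .
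$$
Hence $\val a'_\beta(0)\ge1/4$. The $a_\alpha(t_i^\flat)$ are integral combinations of the $a'_\beta(0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:bounded}]
Order the monomials in $t$ by degree and then lexicographically. By Dickson's lemma there are $\bar g_1,\dots,\bar g_l\in J$ such that the lowest monomial of any nonzero element of $J$ is divisible by that of some $\bar g_j$. Shrink $T$, and localize $\Lambda$ accordingly, so that the lowest coefficients of the $\bar g_j$ become units. Formal division writes every $g\in J$ as $\sum h_j\bar g_j$, with $\operatorname{ord}h_j\ge\operatorname{ord}g-\operatorname{ord}\bar g_j$. It follows that all digits of $\rho(\tau)$ lie in $\mathfrak j=(\bar g_1,\dots,\bar g_l)R$. Lift the $\bar g_j$ to $g_j\in W(\Lambda)[[t]]$. Reducing modulo $p$ and using Lemma~\ref{L:small}, we get $\val g_j(\tilde w_i,t(b_i))\ge1/4$. This proves (1).

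For an integer $N\ge l$, each product of powers of the $\bar g_j$ generating $\mathfrak j^{(N)}$ is divisible by a product of $N-l$ of the $\bar g_j$. Subtracting Teichm\"uller lifts digit by digit, as in \eqref{E:split}, gives
$$
W(\mathfrak j^{(N)})\subseteq([\bar g_1],\dots,[\bar g_l])^{N-l}\,W(R)\subseteq(p,g_1,\dots,g_l)^{N-l}\,W(R).
$$
Let $\pi:W(R)\to W(\Lambda)[[t]]$ be the $W(\Lambda)[[t]]$-linear map that keeps the monomials with integer exponents. Since $\Phi^k(\tau-\sigma^0)\to0$ in the $t$-adic topology,
$$
\sigma=\pi(\tau)+\sum_{k\ge0}\pi\bigl(\Phi^k\rho(\tau)\bigr).
$$
The $k$-th term has order at least $p^k/8$ in $t$ and denominator at most $p^{c(k+1)}$, so the equality holds at every point of the open polydisc. When $p^k\ge l$, that term lies in $p^{-c(k+1)}(p,g_1,\dots,g_l)^{p^k-l}$. Replace $g_j$ by $\varpi y_j$ in such an expression. The result is divisible by $p^{-c(k+1)}\varpi^{p^k-l}$, which tends to $0$. The new series converges to the required $P$.
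\end{proof}

\section{Deforming a zero}\label{S:deform}

Let $V$ be the smallest closed subvariety of the total space of $\Fil^0\mathcal E$ over $\bar K$ that contains almost all of the points $(b_i,\sigma_i(b_i))$. It is irreducible and dominates $Y$. Near a point $v_\infty\in V$ above $b$, parallel transport defines an analytic map $\lambda:V\to\mathcal E_b$. The rank of its differential is that of the covariant derivative of the tautological section. So $\lambda$ has constant rank on a smooth dense Zariski open subset $V^\circ$, which we take to lie over the smooth locus of $Y$.

\begin{pro}\label{P:deform}
There are a point $v_\infty\in V^\circ(\bar K)$, above some $b$, and an algebraic subset $\mathcal C\subseteq\mathcal E_b$ through $\lambda(v_\infty)$, such that the germ of $\mathcal C$ lies in the image of the germ of $V$, and the germ $\lambda^{-1}(\mathcal C)$ is Zariski dense in $V$.
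\end{pro}

\begin{proof}
\emph{Step 1: A finite family containing the zeros.}
Write $z=(z_1,\dots,z_N)$ for the variables $(t,y)$, and put
$$
\mathcal A_N=\varinjlim_{0\ne a\in\Lambda}W(\Lambda[1/a])[\varpi][[z_1,\dots,z_N]].
$$
By Proposition~\ref{P:bounded}(1), any element can be evaluated, for almost all $i$, at
$$
\zeta_i=\bigl(\tilde w_i,\ t(b_i),\ g(\tilde w_i,t(b_i))/\varpi\bigr).
$$
The elements vanishing at almost all $\zeta_i$ form a prime ideal $\mathfrak P$. It contains the $\varpi y_j-g_j$ and does not contain $\varpi$.

The ring $\mathcal A_0$ is a discrete valuation ring. An element of $\mathcal A_N$ not divisible by $\varpi$ becomes distinguished in $z_N$ after a substitution $z_j\mapsto z_j+z_N^{e_j}$ for $j<N$ and the inversion of one element of $\Lambda$. Weierstrass division then applies to it. The usual induction shows that $\mathcal A_N$ is Noetherian, and that after such substitutions $\mathcal A_N/\mathfrak P$ is a finite extension of some $\mathcal A_e$.

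Choose generators of $\mathfrak P$ that include the $\varpi y_j-g_j$ and the successive Weierstrass polynomials. Shrink $T$ so that they are defined over $\Lambda$. Let $Q$ be the quotient of $W(\Lambda)[\varpi][[z]]$ by these generators. It is a finitely presented module over $Q_0=W(\Lambda)[\varpi][[z_1,\dots,z_e]]$, and $Q\otimes_{Q_0}\mathcal A_e=\mathcal A_N/\mathfrak P$. Thus $Q\otimes_{Q_0}\Frac Q_0$ is a field of characteristic zero. So there is a nonzero $\Delta\in pQ_0$ such that $Q[1/\Delta]$ is a domain, finite \'etale over $Q_0[1/\Delta]$, and embedded in $\Frac(\mathcal A_N/\mathfrak P)$. By Proposition~\ref{P:bounded}(2), the pair $(t,P)$ defines a $Q[1/\Delta]$-point of the total space of $M$ whose closure over $K$ is that of $V$.

Fix an index $i$ such that $\zeta_i$ is a point of $Q[1/\Delta]$ and $v_\infty=(b_i,\sigma_i(b_i))$ lies in $V^\circ$. Put $b=b_i$.

\emph{Step 2: Generic points converging to $v_\infty$.}
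Choose $q=p^f$ such that $k\subseteq\mathbb F_q$ and such that $w_i$ and $\sigma_i^0$ are defined over $\mathbb F_q$ and $W(\mathbb F_q)$. Choose local parameters $\epsilon_1,\dots,\epsilon_m$ of $T_{\mathbb F_q}$ at $w_i$. The point $\tilde w_i$ lifts to an embedding $\Lambda\subseteq\bar k[[\epsilon^{1/p^\infty}]]$.

Let $\Omega$ be a complete algebraically closed extension of $\CC_p$ containing elements $\alpha_1,\dots,\alpha_m$ and $\beta_1,\dots,\beta_e$ whose absolute values are less than $1$ and multiplicatively independent modulo $p^\QQ$. Choose compatible $p$-power roots of the $\alpha_j$. For $k\ge1$ define $\theta_k:Q_0\to\OO_\Omega$, linearly over $W(\bar k)[\varpi]$, by
$$
[\epsilon_j]\longmapsto\alpha_j^{q^k},\qquad z_j\longmapsto z_j(\zeta_i)+\beta_j^k .
$$
These maps converge pointwise to evaluation at $\zeta_i$. Each is injective, because the nonzero terms in the expansion of an element around $\zeta_i$ have distinct absolute values.

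By the implicit function theorem, for large $k$ they extend to $Q[1/\Delta]$, still converging to $\zeta_i$. The extensions are injective because $Q[1/\Delta]$ is a domain finite over $Q_0[1/\Delta]$. By Weierstrass division they are evaluations at points of the open polydisc. We obtain points $v_k\in V(\Omega)$, generic over $\bar K$, that converge to $v_\infty$. By Proposition~\ref{P:bounded}(2), $v_k$ lies on the graph of $\sigma^{(k)}=\theta_k(\sigma)$, which is a horizontal section on the residue polydisc of $w_i$.

\emph{Step 3: The sections form a Frobenius orbit.}
Let $D$ be the space of horizontal sections on that polydisc. Evaluation at $b$ embeds $D$ in $\mathcal E_b$, and under this embedding $\lambda(v_k)=\sigma^{(k)}$. The lift $x_j\mapsto x_j^q$ preserves the polydisc, and $\Phi^f$ induces a linear automorphism $\Psi$ of $D$.

Expand $\sigma^0$ in the $[\epsilon_j]$. Its coefficients lie in $W(\mathbb F_q)$, because a $\Phi$-invariant vector over $W(\bar k[[\epsilon^{1/p^\infty}]])$ is determined by its value at $\epsilon=0$. The coefficients of the $[x_j|_T]$ also lie in $W(\mathbb F_q)$. On series with such coefficients, $\theta_k\phi^f=\theta_{k+1}$. Applying $\theta_k$ to $\Phi^f\sigma^0=\sigma^0$ therefore shows that $\Psi\sigma^{(k+1)}$ and $\sigma^{(k)}$ agree at the point $x=\theta_k[x|_T]$. Both are horizontal and the residues are nilpotent, so
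$$
\Psi\sigma^{(k+1)}=\sigma^{(k)} .
$$
In the limit, $\Psi\sigma_i=\sigma_i$. The vectors $\eta_k=\sigma^{(k)}-\sigma_i$ form an orbit of $\Psi^{-1}$ that tends to $0$. They lie in the sum $D^+$ of the generalized eigenspaces of $\Psi^{-1}$ for eigenvalues of absolute value less than $1$.

\emph{Step 4: The closure of the orbit is algebraic.}
Work over a finite extension of $K$ over which $V$, $v_\infty$ and the eigenvalues are defined. Let $\mathcal I$ be the ideal of analytic germs on $D^+$ that vanish at $\eta_k$ for all large $k$. It is radical and stable under $\Psi$. Decompose a power series according to the generalized eigenvalues of $\Psi$. Each component is a polynomial, since $\Psi^{-1}$ is contracting on $D^+$. The components of an element of $\mathcal I$ lie in $\mathcal I$ modulo every power of the maximal ideal. By Krull's intersection theorem they lie in $\mathcal I$ and generate it.

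Thus $\mathcal I$ defines the germ of an algebraic set. Let $\mathcal C$ be its translate by $\sigma_i$. Since $\lambda$ has constant rank, its image is a smooth closed germ. That germ contains the $\sigma^{(k)}$, and hence the germ of $\mathcal C$. Finally, $\lambda^{-1}(\mathcal C)$ contains the generic points $v_k$ for all large $k$.
\end{proof}

\begin{rem}[Passing to $\CC$]\label{R:complex}
The conclusions of Proposition~\ref{P:deform} can be checked on formal germs, and the Taylor series of $\lambda$ is determined algebraically by $\nabla$. They therefore hold for complex parallel transport under $\bar K\cong\CC$. Some branch of $\lambda^{-1}(\mathcal C)$ is Zariski dense in $V$, and $\lambda$ is a submersion onto its image. So we obtain a connected complex manifold $\Sigma$ satisfying the hypothesis of Proposition~\ref{P:AS} below.
\end{rem}

\section{The abelian scheme and the zero locus}\label{S:end}

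\subsection{Functional transcendence}\label{S:AS}
Replace $Y$ by a connected finite \'etale cover of its smooth locus on which the algebraic monodromy group $G$ of $\EE$ is connected. By Deligne's semisimplicity theorem, $G$ is an extension of a semisimple group by a group of translations $H'\subseteq H_\QQ$. The corresponding local system $\HH'$ is the smallest subsystem of $\HH_\QQ$ from which $[\nu]$ comes, and this description is compatible with extension of scalars.

Moreover, $\HH'$ is a subvariation of Hodge structure. Indeed, $[\nu]$ is a Hodge class in $H^1(Y,\HH_\QQ)$. So the endomorphisms of the local system $\HH_\QQ$ that kill $[\nu]$ form a sub-Hodge structure, and $\HH'$ is their common kernel.

\begin{pro}\label{P:AS}
Let $\Sigma$ be a connected complex manifold with holomorphic maps $y$ to the universal cover $\widetilde Y$ and $e$ to $E_\CC$. Suppose that $e$ lies over $1$ and in $\Fil^0_y$, that the image of $\Sigma$ in $Y$ is Zariski dense, and that $e$ is a submersion onto an open subset of a smooth algebraic variety $\mathcal C$. Then $\HH'$ has type $\{(-1,0),(0,-1)\}$ and rank at most $2\dim Y$.
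\end{pro}

\begin{proof}
For $s\in\Fil^0\mathcal E_y$, let $\Theta_{y,s}$ be the sum of $\Fil^0\mathcal E_y$ and the image of the Kodaira--Spencer map $T_yY\to\mathcal E_y/\Fil^0$ at $s$. Griffiths transversality gives
\begin{equation}\label{E:Theta}
\Theta_{y,s}\subseteq\Fil^{-1},\qquad\dim\Theta_{y,s}/\Fil^0\le\dim Y .
\end{equation}
Let $\mathcal P=\pi_1(Y)\backslash(\widetilde Y\times G_\CC)$. This is an algebraic bundle of frames of $\mathcal E$, because the connection is regular. The form $\omega=g^{-1}dg$ on it is algebraic. Let $\mathcal W\subseteq\mathcal P\times\mathcal C$ be the Zariski closure of the points $(y,1,e)$ of $\Sigma$. The conditions
$$
ge\in\Fil^0_y,\qquad g\,T_e\mathcal C\subseteq\Theta_{y,ge}
$$
hold on $\Sigma$, the second by differentiating the first. They are constructible, so they hold on a smooth dense open subset $\mathcal W^\circ$. We may assume that $\omega$ has constant rank there. Differentiating the first condition along $\mathcal W^\circ$ and using the second, we obtain
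\begin{equation}\label{E:omega}
g\,\omega(\xi)\,e\in\Theta_{y,ge}\qquad\text{for all }\xi\in T\mathcal W^\circ .
\end{equation}

We claim that $\omega$ maps each tangent space onto $\mathfrak g=\operatorname{Lie}G_\CC$. Locally, $g$ maps $\mathcal W^\circ$ onto a submanifold of $G_\CC$, so the image of $\omega$ depends only on $g$. It is therefore locally constant on $\Sigma$, where $g=1$. By Zariski density it is a fixed subspace $\mathfrak h$, and the Maurer--Cartan equation shows that $\mathfrak h$ is a Lie subalgebra.

Let $G_1$ be the smallest algebraic subgroup whose Lie algebra contains $\mathfrak h$. On the universal cover of $\mathcal W^\circ$ the map $g$ takes values in $G_1$. So $G_1$ contains the image of $\pi_1(\mathcal W^\circ)$, which has finite index in the monodromy group. Hence $G_1=G_\CC$, and $\mathfrak h\supseteq[\mathfrak g,\mathfrak g]$ by \cite[Cor.~7.9]{Bor}. The abelianization of $G$ is a vector group, so $\mathfrak h$ is algebraic. Thus $\mathfrak h=\mathfrak g$.

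An element $h\in H'\subseteq\mathfrak g$ sends $e$ to $h$. So \eqref{E:omega} gives $H'_\CC\subseteq\Theta_{y,ge}$. Since $\HH'$ has weight $-1$, both assertions follow from \eqref{E:Theta}.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{T:abelian}]
Exclude the places discarded in \S\ref{S:crys} for the finitely many strata. We may assume $\dim Y>0$. Some stratum $S$ covers the generic point of $Y$, and we replace $Y$ by a component of its preimage that dominates it. The given points lift to a Zariski dense set. By Proposition~\ref{P:deform}, Remark~\ref{R:complex} and Proposition~\ref{P:AS}, the saturated lattice in $\HH'$ defines a polarizable abelian scheme $\mathbf A$ of relative dimension at most $\dim Y$.

Let $\Pi:\HH\to\HH'$ be an integral multiple, say $N$ times, of the orthogonal projection. Then $\alpha=\Pi_*\nu_Z$ is an admissible normal function with values in $\mathbf A$, hence an algebraic section \cite{Sai}. (This also follows from the definability of mixed period maps \cite{BBKT} and the definable Chow theorem.) After enlarging $N$, the normal function $N\nu_Z-\alpha$ has trivial topological class. By the theorem of the fixed part it is constant.
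\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $Y_0$ be an irreducible component of the Zariski closure of the zeros. We show that every point of $Y_0$ is a zero; we may assume $\dim Y_0>0$. Let $Y\to Y_0$, $\mathbf A$, $\Pi$ and $\alpha$ be as in the previous proof, and let $\mathbf A^c\subseteq\mathbf A$ be the constant part. Through $\bar F_v\cong\CC$, the varieties and the section are defined over a finite extension $L$ of $F_v$. Enlarge $L$ so that $\nu_{Z,v}$ vanishes over $L$ at some $b_0\in Y(L)$.

\emph{Step 1: The map $\Pi$ is Galois equivariant.}
Let $j:T_\ell\mathbf A\to\HH_\ell$ be the inclusion over $\bar L$. It sends $[\alpha]$ to $N[\nu]$, and both classes are Galois invariant. So the difference between $j$ and any of its conjugates kills $[\alpha]$. By minimality of $\HH'$, that difference is zero. The polarization obtained from the Lefschetz decomposition is Galois invariant too. Hence $\Pi:\HH_\ell\to T_\ell\mathbf A$ is a morphism of sheaves on $Y_L$ for every $\ell$.

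\emph{Step 2: The topological class is torsion.}
Let $\kappa$ be the Kummer map with values in the cohomology of the full Tate module, and let $\nu$ be the class of $\prod_\ell\EE_\ell$ on $Y_L$. The points of an abelian variety over a $p$-adic field form a profinite group with finite torsion. So $\kappa$ is injective on such points, and the Tate module has no nonzero invariants.

The class $\kappa(\alpha)-\Pi_*\nu$ is geometrically trivial, so it comes from $H^1(L,T\mathbf A^c)$. Evaluating at $b_0$ shows that $\alpha(b_0)$ maps to zero in $\mathbf A/\mathbf A^c$. Subtract the constant section $\alpha(b_0)$ from $\alpha$. The constant class now vanishes at $b_0$, and $H^1(L,T\mathbf A^c)\to H^1(L,T\mathbf A_{b_0})$ is injective. Therefore $\kappa(\alpha)=\Pi_*\nu$. It follows that $\alpha$ vanishes at every zero of $\nu_{Z,v}$ in $Y$. These are Zariski dense, so $\alpha=0$ and $[\nu]$ is torsion.

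\emph{Step 3: The class $\nu$ vanishes.}
For each $\ell$, the sheaf $\EE_\ell\otimes\QQ$ is now the direct sum of its geometric invariants and the nonconstant part of $\HH_\ell\otimes\QQ$. Both summands are stable under $\pi_1(Y_L)$. Let $e\in\EE_{\ell,b_0}$ be a Galois invariant vector lying over $1$. Its component in the second summand is zero by Lemma~\ref{L:Tate}(1). Thus $e$ is fixed by the geometric fundamental group and by the decomposition group of $b_0$, hence by $\pi_1(Y_L)$. So $\nu=0$ on $Y_L$.

Let $Y_1$ be the normalization of $Y_0$ in the function field of $Y$. The Galois group of that field surjects onto $\pi_1(Y_{1,L})$, so $\nu$ vanishes on $Y_{1,L}$. Since $Y_1\to Y_0$ is surjective, every point of $Y_0$ is a zero. The zero locus is therefore closed. It is stable under $\operatorname{Gal}(\bar F_v/F_v)$, hence defined over $F_v$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:compare}]
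Both zero loci are closed, by Theorem~\ref{T:main} and \cite{BP,Sch}. It suffices to show that each is all of $B$ exactly when $[\nu]=0$. If $[\nu]=0$, both normal functions come from the fixed part of $\HH$, which is zero. If $\nu_Z=0$, then clearly $[\nu]=0$. If every point is a zero of $\nu_{Z,v}$, then $[\nu]$ is torsion by Step 2 above, and Step 3 applied to $B$ gives $[\nu]=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Ceresa}]
Apply Theorem~\ref{T:abelian}(b) to the moduli space with a level structure. The primitive part of $\bigwedge^3H^1$ is an irreducible variation of Hodge level three. The class of the Ceresa cycle in it is a nonzero multiple of the Johnson class \cite{Hai}. Both facts persist on generically finite covers, so the normal function is not of abelian type.
\end{proof}

\begin{rem}[The coefficients]
Theorem~\ref{T:main} fails if $\widehat\ZZ$ is replaced by $\ZZ_p$ or by $\QQ_p$. For the identity section of a constant family of elliptic curves $E\times E\to E$, the zeros would be the points of order prime to $p$, or all the torsion points. The same example shows that the bound on the dimension in Theorem~\ref{T:abelian}(b) is attained.
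\end{rem}

\end{document}
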